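\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bx}{\mathbb X}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\sss}{S^2\!\times\! S^2}
\newcommand{\cpone}{\mathbb C\mathrm P^1}
\newcommand{\cptwo}{\mathbb C\mathrm P^2}
\newcommand{\cptwobar}{\overline{\mathbb C\mathrm P}{}^2}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Stable smoothing and undecidability in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm can decide whether a closed topological $4$-manifold admits a smooth structure, answering a question of Bastl et al. The manifolds that we construct have trivial Kirby--Siebenmann invariant and a common odd intersection form, and each becomes smoothable after a single blowup. We also show that smoothability is undecidable for locally flat links of spheres in a fixed simply-connected $4$-manifold. The obstruction is a version of Furuta's $10/8$ inequality for amenable covers.
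\end{abstract}

\maketitle

\section{Introduction}

A closed topological $4$-manifold with vanishing Kirby--Siebenmann invariant acquires a smooth structure after connected sum with enough copies of $\sss$ \cite[\S8.6]{FQ}. By the theorems of Freedman \cite{Fr} and Donaldson \cite{Do}, the extra summands cannot always be omitted, and one would like a criterion that tells when they can. In other dimensions the corresponding problem for PL structures has a simple solution: there is no obstruction below dimension four, and above it the Kirby--Siebenmann class is the only one. For closed simply-connected $4$-manifolds, the $11/8$ conjecture would give an equally effective answer in terms of the intersection form.

Among the open questions in their study of algorithms for $4$-manifolds, Bastl et al.\ \cite[\S1]{BBC} ask whether there is an algorithm that takes a topological $4$-manifold as input and decides whether it is smoothable. Markov's theorem \cite{Ma} and its refinements \cite{Go,Ta,FHK} do not answer this. They concern the recognition of manifolds that are smooth to begin with, and every finitely presented group is the fundamental group of such a manifold. This paper shows that there is no such algorithm.

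To state the results we need a finite description of a manifold that may have no triangulation.

\begin{definition}
A \emph{capped triangulation} is a PL triangulation of a compact connected oriented $4$-manifold $W$ whose boundary is an integral homology sphere. It describes the closed manifold $W\cup\Delta$, where $\Delta$ is Freedman's contractible manifold with the same boundary. A topological $4$-manifold $M$ is \emph{$n$-stably smoothable} if $M\cs n\,\sss$ is smoothable.
\end{definition}

This is the input format of \cite[\S3]{BBC}, except that $W$ need not be simply-connected. Little depends on the format, since each of our examples is the connected sum of an explicitly triangulated manifold with one fixed simply-connected manifold.

We write $\approx$ and $\cong$ for orientation preserving homeomorphism and diffeomorphism. Following \cite{AKMR}, we put $X^+=X\cs\cptwo$ and $\bx_{p,q}=p\,\cptwo\cs q\,\cptwobar$, and denote by $X/S$ the blowdown of a sphere $S$ of self-intersection $+1$. Throughout the paper,
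\[
A=\langle x_1,\dots,x_g \mid r_1,\dots,r_s\rangle
\]
is a finitely presented \emph{solvable} group with unsolvable word problem. Such a group exists by a theorem of Kharlampovich \cite{Kh}. A \emph{word} means a word in the $x_i^{\pm1}$.

\begin{thm}\label{T:A}
There is an algorithm that assigns to each word $w$ a capped triangulation of a closed topological $4$-manifold $M_w$, with the following properties.
\begin{itemize}
\item[\bf a)] If $w=1$ in $A$, then $M_w$ is smoothable.
\item[\bf b)] If $w\ne1$ in $A$, then $M_w$ is not homotopy equivalent to any closed smooth manifold.
\item[\bf c)] The $M_w$ have trivial Kirby--Siebenmann invariant, isomorphic homology groups and isomorphic odd intersection forms, and every $M_w^+$ is smoothable.
\end{itemize}
In particular, no algorithm decides whether a closed topological $4$-manifold is smoothable.
\end{thm}

A closed $4$-manifold can be triangulated exactly when it can be smoothed (see \cite[\S3]{BBC}), so triangulability is undecidable as well.

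Our use of a single blowup and its exceptional sphere follows the work of Auckly, Kim, Melvin and Ruberman \cite{AKMR} on stable isotopy. They confine an exotic phenomenon to a compact piece, a cork, where it is undone by one positive blowup. The blown-up piece records the phenomenon in a sphere of self-intersection $+1$. The piece can then be implanted in other manifolds, where gauge theory is applied to the blowdown, and where the sphere becomes standard as soon as suitable extra summands are available. In their Brunnian links, the missing summand is released by deleting a component.

Our construction has a similar shape, but concerns the existence of smooth structures. Our piece is a sum $E$ of many $E_8$ manifolds. It is far from smoothable, but $E^+$ is smoothable however large $E$ is. We place $E$ next to a single surgered loop, which releases a $\cptwo$ summand when $w=1$. When $w\neq1$, the same surgery produces a manifold with an infinite solvable cover that is spin, and in this cover the $E_8$ summands are too dense to be smoothed.

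The problem stays undecidable both very near to and very far from the smoothable manifolds, when distance is measured by stabilization with $\sss$.

\begin{thm}\label{T:B}
{\bf a)} There is a computable sequence of $1$-stably smoothable closed $4$-manifolds for which no algorithm decides which terms are smoothable.

{\bf b)} For any $j\ge0$, the manifolds in Theorem~\ref{T:A} can be chosen so that $M_w$ is not $j$-stably smoothable when $w\ne1$.
\end{thm}

Blowing up converts Theorem~\ref{T:A} into a statement about spheres in smooth manifolds. Individual non-smoothable surfaces have been known since the 1980s; see Conway and Galvin \cite{CG} for the history and for recent examples in $S^4$.

\begin{thm}\label{T:C}
{\bf a)} From a word $w$ one can compute a closed smooth $4$-manifold $Z_w$ and a class $\xi_w\in H_2(Z_w)$ of square $+1$, represented by a locally flat sphere, such that $\xi_w$ is represented by a smooth sphere if and only if $w=1$ in $A$.

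{\bf b)} There are fixed integers $p,q$ and locally flat links $L_w\subset\bx_{p,q}$ of $2$-spheres, computable from $w$, such that $L_w$ is topologically isotopic to a smooth link if and only if $w=1$ in $A$. Every $L_w$ is topologically isotopic to a smooth link in $\bx_{p,q}^+$.
\end{thm}

All of the non-smoothability statements come from one inequality. Here $b_2^{(2)}(X;f)$ is the second $L^2$-Betti number of the cover of $X$ determined by $f$.

\begin{thm}\label{T:D}
Let $X$ be a closed connected oriented smooth $4$-manifold, $B$ an amenable group, and $f:X\to K(B,1)$ a map that is surjective on fundamental groups. Suppose that $w_2(X)\in f^*H^2(B;\Z/2)$ and that $f_*[X]=0$ in $H_4(B;\Q)$. Then
\[
b_2^{(2)}(X;f)\ \ge\ \tfrac{10}{8}\,|\sigma(X)|.
\]
\end{thm}

\begin{remark}
The fundamental group of $M_w$ varies with $w$. We do not settle the smoothability problem for any fixed fundamental group, and in particular we say nothing about the $11/8$ conjecture.
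\end{remark}

\subsection*{Finite covers versus amenable covers}
The closest earlier non-smoothability results pass to finite covers. Friedl, Hambleton, Melvin and Teichner \cite{FHMT} applied Donaldson's theorem in this way to a manifold with infinite cyclic fundamental group and standard intersection form, and Bohr \cite{Bo} applied Furuta's theorem to covers of even manifolds. An $L^2$ form of Furuta's inequality was proposed by Kato \cite{Ka}. For universal covers of spin manifolds with residually finite fundamental group, it follows from L\"uck's approximation theorem \cite[Chapter 13]{Lu}.

Such arguments cannot prove Theorem~\ref{T:A}. The words that are trivial in $A$ can be listed by a machine, so the nontrivial ones cannot. Hence any obstruction that is certified by a finite computation, such as the intersection form of a finite cover, must miss some non-smoothable $M_w$. For the same reason, given any sound recursively axiomatized theory, there is a non-smoothable $M_w$ whose non-smoothability the theory does not prove.

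We therefore replace finite covers with F\o lner pieces of an infinite cover, which we close up using a bordism. The estimate for their Betti numbers goes back to Cheeger and Gromov \cite{ChG}; see also \cite{DM}. Surgery on a loop whose null-homotopy is undecidable is Markov's device. In a different subject, Slofstra \cite{Sl} used Kharlampovich's group in a similar way, to detect a central involution in approximate finite models.

\section{Some standard constructions}\label{S:prelim}

This section collects the results that we quote and the constructions used later.

\subsection*{Topological manifolds and the $10/8$ theorem}
Closed simply-connected oriented topological $4$-manifolds are classified by the intersection form and the Kirby--Siebenmann invariant. Every unimodular form occurs, and for an even form the invariant is $\sigma/8$ mod $2$ \cite{Fr,FQ}. We use freely the following facts from \cite{FQ}. Equally oriented locally flat balls in a connected $4$-manifold are ambiently isotopic, so connected sums are well-defined. The Kirby--Siebenmann invariant is additive. Locally flat surfaces have normal bundles, which are unique up to ambient isotopy.

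\begin{theorem}\label{T:wall}
If $p,q\ge2$, every orientation preserving homeomorphism of $\bx_{p,q}$ is topologically isotopic to a diffeomorphism.
\end{theorem}

Indeed, the action on homology is realized by a diffeomorphism by Wall \cite{Wa}, and it determines the topological isotopy class by Perron \cite{Pe} and Quinn \cite{Qu}; see also \cite{GGHKP}.

\begin{theorem}\label{T:furuta}
Every closed smooth spin $4$-manifold $Q$ satisfies $b_2(Q)\ge\frac{10}{8}|\sigma(Q)|$.
\end{theorem}

For connected $Q$ with arbitrary fundamental group, this is due to Furuta \cite{Fu} in the indefinite case and to Donaldson \cite{Do} in the definite case. The disconnected case follows by summing over components.

\subsection*{Doubles and surgery on loops}
Let $P$ be a presentation with $d$ generators and $e$ relators, and let $\varepsilon$ assign $0$ or $1$ to each relator. Draw a Kirby diagram with a dotted circle for each generator and a $2$-handle for each relator, attached along a curve that spells the relator, with framing given by $\varepsilon$. The resulting handlebody $H$ is homotopy equivalent to the presentation complex $K(P)$, and $w_2(H)$ is represented by the cellular cocycle $\varepsilon$ \cite[\S5.7]{GS}. Let
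\[
N(P,\varepsilon)=\partial(H\times I)
\]
be the double of $H$. It contains a copy of $H$, and a triangulation of it can be computed from the diagram.

\begin{assertion}\label{A:double}
The manifold $N=N(P,\varepsilon)$ has $\sigma(N)=0$ and $\chi(N)=2(1-d+e)$. The map $\kappa:N\subset H\times I\simeq K(P)$ is an isomorphism on fundamental groups, and $w_2(N)=\kappa^*[\varepsilon]$.
\end{assertion}

This holds because $N$ bounds $H\times I$, which is built from $N\times I$ with handles of index at least $3$. Note that adding a generator to $P$ changes $N$ by connected sum with $S^1\times S^3$, and adding a relator changes it by surgery on a loop representing that relator.

Homotopic loops in a $4$-manifold are isotopic, and removing finitely many loops does not change the fundamental group. This gives the following well-known fact \cite[\S5.2]{GS}.

\begin{assertion}\label{A:surgery}
Let $\gamma$ be a null-homotopic embedded loop in an oriented smooth $4$-manifold, disjoint from a finite union $\Lambda$ of loops. Then surgery on $\gamma$ has the effect of a connected sum, performed away from $\Lambda$, with either $\sss$ or $\cptwo\cs\cptwobar$.
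\end{assertion}

\subsection*{$L^2$-Betti numbers}
Let $X$ be a finite complex, and let $\wt X$ be the regular $B$-cover determined by a map $f:X\to K(B,1)$. Let $\Pi$ be the orthogonal projection from the real square-summable $i$-chains of $\wt X$ onto those that are both closed and coclosed. By definition
\begin{equation}\label{E:trace}
b_i^{(2)}(X;f)=\sum_\tau\langle\Pi\tau,\tau\rangle,
\end{equation}
where $\tau$ runs over one lift of each $i$-cell of $X$. The summands are nonnegative and do not depend on the lifts.

\begin{lemma}\label{L:betti}
Let $X$ be a closed connected oriented smooth $4$-manifold whose fundamental group has $d$ generators. If $B$ is infinite and $f$ is surjective on fundamental groups, then $b_2^{(2)}(X;f)\le\chi(X)+2(d-1)$.
\end{lemma}

\begin{proof}
We use the standard properties listed in \cite[Theorem 1.35]{Lu}. Choose a map to $X$ from a wedge $R$ of $d$ circles that is surjective on fundamental groups. The $B$-covers of $R$ and $X$ are connected and infinite, so $b_0^{(2)}$ vanishes for both. The map of covers is onto on $H_1$, so $b_1^{(2)}(X)\le b_1^{(2)}(R)=d-1$. Poincar\'e duality and the Euler characteristic formula give $b_2^{(2)}(X)=\chi(X)+2b_1^{(2)}(X)$.
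\end{proof}

\section{A sphere that is smoothed by one blowup}\label{S:local}

Fix an integer $j\ge0$, needed only for Theorem~\ref{T:B}\,b), and an integer $m$ with
\begin{equation}\label{E:m}
2m>s+1+j .
\end{equation}
Let $W_0$ be the boundary sum of $2m$ copies of the negative definite $E_8$ plumbing, and let $E$ be the closed manifold obtained by capping $W_0$ with a contractible manifold. Then $E$ is simply-connected and spin, with $b_2(E)=16m$, $\sigma(E)=-16m$ and trivial Kirby--Siebenmann invariant.

The intersection form of $E^+$ is odd and indefinite, hence diagonal. Freedman's classification therefore gives
\begin{equation}\label{E:dissolve}
E^+\approx\bx_{1,16m},\qquad\text{and likewise}\qquad E\cs 3m\,\sss\approx m\,K3 .
\end{equation}
Fix the first of these homeomorphisms. Write $C=\bx_{1,16m}$, and let $S\subset C$ be the image of the exceptional sphere of $E^+$. Thus $S$ is locally flat, $C/S\approx E$, and $w_2(C)$ is dual to $[S]$. The pair $(C,S)$ plays the role of the blown-up cork in \cite{AKMR}. Connected sums with $C$ will always be taken away from $S$.

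\begin{proposition}\label{P:local}
Let $\cpone$ be the exceptional sphere of the blowup $C^+$.
\begin{itemize}
\item[\bf a)] Given a smooth ball in $C^+$ disjoint from $S\cup\cpone$, there is a homeomorphism $h$ of $C^+$ that is the identity on the ball and carries $S$ to $\cpone$.
\item[\bf b)] The sphere $S$ is topologically isotopic in $C^+$ to a smooth sphere.
\end{itemize}
\end{proposition}

\begin{proof}
Under $C^+\approx E\cs\cptwo\cs\cptwo$, the spheres $S$ and $\cpone$ are the exceptional spheres of the last two summands. Let $h$ be an orientation preserving homeomorphism that interchanges these summands. The given ball and its image are equally oriented locally flat balls in the connected manifold $C^+-\cpone$. We may therefore compose $h$ with a homeomorphism supported there to make it the identity on the ball. This proves a).

Since $C^+=\bx_{2,16m}$, Theorem~\ref{T:wall} shows that $h$ is isotopic to a diffeomorphism $h'$. Then $S=h^{-1}(\cpone)$ is isotopic to the smooth sphere $h'^{-1}(\cpone)$.
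\end{proof}

\section{Conditional blowups and the proofs of Theorems \ref{T:A} and \ref{T:B}}\label{S:conditional}

Fix a diagram for the presentation $\langle x_1,\dots,x_g,t\mid r_1,\dots,r_s\rangle$ of $A*\Z$ with all framings zero, and let $N$ be the corresponding double. It is spin, by Assertion~\ref{A:double}. For a word $w$, put
\[
\rho_w=[\,t,\;wtw^{-1}],\qquad
P_w=\langle x_1,\dots,x_g,t\mid r_1,\dots,r_s,\rho_w\rangle .
\]
Add to the diagram a $2$-handle for $\rho_w$ with framing $1$. Thus $\varepsilon(r_i)=0$ and $\varepsilon(\rho_w)=1$. Call the resulting handlebody $H_w$, and define
\[
N_w=N(P_w,\varepsilon),\qquad M_w=N_w\cs E .
\]
By Assertion~\ref{A:double},
\begin{equation}\label{E:numbers}
\chi(M_w)=2(1-g+s)+16m,\qquad \sigma(M_w)=-16m .
\end{equation}
Since $\rho_w$ is a commutator, its $2$-handle carries a class in $H_2(H_w;\Z)$, and this class has square $1$. In particular $N_w$ is never spin.

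\subsection*{Trivial words}
The manifold $N_w$ is obtained from $N$ by surgery on a loop representing $\rho_w$.

\begin{lemma}\label{L:trivial}
If $w=1$ in $A$, then $N_w\cong N\cs\cptwobar\cs\cptwo$. The sums may be taken away from any finite set of loops in $N$ that miss the surgery loop.
\end{lemma}

\begin{proof}
In $\pi_1(N)=A*\Z$ we have $\rho_w=[t,t]=1$, so Assertion~\ref{A:surgery} applies. The new summand cannot be $\sss$, because $N$ is spin and $N_w$ is not.
\end{proof}

\subsection*{Nontrivial words}
Consider the real Clifford algebra with generators $e_a$ for $a\in A$, where $e_a^2=1$ and $e_ae_b=-e_be_a$ for $a\ne b$. Let $\Gamma$ be the group of units generated by the $e_a$. It contains $-1$, and $\Gamma/\{\pm1\}=\bigoplus_A\Z/2$. The group $A$ acts on $\Gamma$ by $a\cdot e_b=e_{ab}$, fixing $-1$. We obtain a central extension
\[
1\longrightarrow\{\pm1\}\longrightarrow\Gamma\rtimes A\longrightarrow B\longrightarrow1,
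\qquad B=\Big(\bigoplus\nolimits_A\Z/2\Big)\rtimes A .
\]
Let $\omega\in H^2(B;\Z/2)$ be its class. The group $B$ is infinite and solvable, hence amenable.

\begin{definition}
A closed connected oriented topological $4$-manifold $X$ is \emph{admissible} if $\pi_1(X)$ has $g+1$ generators and there is a map $f:X\to K(B,1)$, surjective on fundamental groups, with $w_2(X)=f^*\omega$ and $f_*[X]=0$.
\end{definition}

Admissibility is a homotopy invariant, since $w_2$ is. It is also preserved by connected sum with a simply-connected spin manifold.

\begin{lemma}\label{L:nontrivial}
If $w\ne1$ in $A$, then $N_w$ and $M_w$ are admissible.
\end{lemma}

\begin{proof}
Map the free group on $x_1,\dots,x_g,t$ to $\Gamma\rtimes A$ by sending $x_i$ to $x_i\in A$ and $t$ to $e_1$. Each $r_i$ maps to the identity. Since $w\ne1$, the relator $\rho_w$ maps to
\[
[e_1,e_w]=e_1e_we_1e_w=-1 .
\]
All relators therefore die in $B$, and we obtain a map $k:K(P_w)\to K(B,1)$. It is surjective on fundamental groups, because $A$ and the image of $e_1$ generate $B$.

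The class $k^*\omega$ is the obstruction to lifting $k$ to $K(\Gamma\rtimes A,1)$. We have specified a lift on the $1$-skeleton, and the obstruction cocycle evaluates each relator in $\{\pm1\}$. By the computation above, this cocycle is $\varepsilon$.

Now put $f=k\circ\kappa:N_w\to K(B,1)$. Assertion~\ref{A:double} gives $w_2(N_w)=f^*\omega$. Also $f_*[N_w]=0$, since $f$ factors through a $2$-complex. So $N_w$ is admissible, and hence so is $M_w=N_w\cs E$.
\end{proof}

The next proposition is the only place where Theorem~\ref{T:D} is used. That theorem is proved in Section~\ref{S:amenable}.

\begin{proposition}\label{P:obstruction}
There is no smooth admissible manifold $X$ with $|\sigma(X)|=16m$ and $\chi(X)\le 2(1-g+s)+16m+2j$.
\end{proposition}

\begin{proof}
For such an $X$, Theorem~\ref{T:D} and Lemma~\ref{L:betti} would give
\[
20m\ \le\ b_2^{(2)}(X;f)\ \le\ \chi(X)+2g\ \le\ 16m+2(s+1+j),
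\]
contradicting \eqref{E:m}.
\end{proof}

\subsection*{Proof of Theorem \ref{T:A}}
From $w$ we compute a triangulation of $N_w$, and form its interior connected sum with a fixed triangulation of $W_0$. This is a capped triangulation of $M_w$.

If $w=1$, then Lemma~\ref{L:trivial} and \eqref{E:dissolve} give
\[
M_w\approx N\cs\cptwobar\cs E^+\approx N\cs\cptwobar\cs C,
\]
which is smooth. This proves a).

If $w\ne1$, then a closed smooth manifold homotopy equivalent to $M_w$ would be admissible by Lemma~\ref{L:nontrivial}. By \eqref{E:numbers}, this contradicts Proposition~\ref{P:obstruction}, and b) follows.

For c), the Kirby--Siebenmann invariant vanishes by additivity, and $M_w^+\approx N_w\cs C$ is smooth. Since $\rho_w$ is a commutator, $H_1(M_w)=H_1(A)\oplus\Z$ for every $w$. Together with \eqref{E:numbers} and Poincar\'e duality, this determines all of the homology groups. The intersection form contains a class of square $+1$ and has negative signature. It is thus odd and indefinite, and so is determined by its rank and signature.

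Finally, by a) and b), an algorithm for smoothability would solve the word problem in $A$. \qed

\subsection*{Proof of Theorem \ref{T:B}}
If $w\ne1$, then $M_w\cs j\,\sss$ is admissible, with signature $-16m$ and Euler characteristic $\chi(M_w)+2j$. It is not smoothable, by Proposition~\ref{P:obstruction}. This proves b).

For a), let $\mathcal U_i$ be the set of words $w$ for which $M_w$ is $i$-stably smoothable. These sets increase with $i$. The set $\mathcal U_0$ is undecidable by Theorem~\ref{T:A}, while $\mathcal U_{3m}$ contains every word by \eqref{E:dissolve}. So there is an $i$ for which $\mathcal U_i$ is undecidable and $\mathcal U_{i+1}$ is decidable.

List the manifolds $M_w\cs i\,\sss$ for $w\in\mathcal U_{i+1}$. This is a computable sequence of $1$-stably smoothable manifolds. An algorithm deciding which terms are smoothable, combined with the one for $\mathcal U_{i+1}$, would decide $\mathcal U_i$. \qed

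\section{Smoothing spheres and links}\label{S:spheres}

We now implant the pair $(C,S)$ in smooth manifolds. Put
\[
Z_w=N_w\cs C,\qquad \xi_w=[S]\in H_2(Z_w),
\]
so that $Z_w/S\approx M_w$. When $w=1$, Lemma~\ref{L:trivial} lets us regroup the summands as
\begin{equation}\label{E:regroup}
Z_w\cong(N\cs\cptwobar)\cs C^+ ,
\end{equation}
with $S$ in its original position in $C^+$.

\subsection*{Proof of Theorem \ref{T:C}\,a)}
Suppose that $w=1$. By Proposition~\ref{P:local}\,b), the class $[S]$ is represented by a smooth sphere in $C^+$. This sphere can be moved off the ball used to form the sum \eqref{E:regroup}, and it then represents $\xi_w$.

Suppose that $w\ne1$ and that a smooth sphere $T$ represents $\xi_w$. Let $\pi:Z_w\to X=Z_w/T$ be the blowdown map. Then $X$ is smooth, with the Euler characteristic and signature of $M_w$. We show that $X$ is admissible, which contradicts Proposition~\ref{P:obstruction}.

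Collapse the summand $C$ and apply the map of Lemma~\ref{L:nontrivial}. This gives $f:Z_w\to K(B,1)$, surjective on fundamental groups, with
\[
f_*[Z_w]=0,\qquad w_2(Z_w)=f^*\omega+\mathrm{PD}(\xi_w).
\]
Since $\pi$ is an isomorphism on fundamental groups, $\pi_1(X)$ has $g+1$ generators and $f$ is homotopic to $f'\circ\pi$ for some $f':X\to K(B,1)$. Since $\pi$ has degree one, $f'_*[X]=0$ and $\pi^*$ is injective on mod $2$ cohomology. Comparing the formula above with $w_2(Z_w)=\pi^*w_2(X)+\mathrm{PD}[T]$ gives $w_2(X)=f'^*\omega$, as required. \qed

\subsection*{Links and the proof of Theorem \ref{T:C}\,b)}
In the boundary of the $1$-handlebody of $H_w\times I$, choose disjoint framed loops that each run once over one of the $g+1$ one-handles. Take them disjoint from the attaching circles of the $2$-handles. They then form a framed link $\Lambda$ in both $N$ and $N_w$. Let $\wh N_w$ be the result of surgery on $\Lambda\subset N_w$.

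The $2$-handles attached to $H_w\times I$ along $\Lambda$ cancel the $1$-handles. So $\wh N_w$ bounds a $5$-ball with $s+1$ two-handles attached, and is therefore a connected sum of $s+1$ sphere bundles over $S^2$. As $C$ is odd,
\[
\wh Z_w:=\wh N_w\cs C\ \cong\ \bx_{p,q},\qquad p=s+2,\quad q=s+1+16m .
\]
Let $L_w\subset\wh Z_w$ consist of $S$ and the $g+1$ smooth belt spheres of the surgeries. This link is specified by a triangulated pair computed from $w$, together with the fixed pair $(C,S)$. An identification of $\wh Z_w$ with $\bx_{p,q}$ can be found by searching through PL homeomorphisms.

Surgering the belt spheres and blowing down $S$ returns $M_w$. If $L_w$ is topologically isotopic to a smooth link, the same operations on that link yield a smooth manifold. This manifold is homeomorphic to $M_w$, by the uniqueness of normal bundles and the fact that every bundle automorphism of $S^2\times S^1$ extends over $D^3\times S^1$. Hence $w=1$, by Theorem~\ref{T:A}.

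Conversely, suppose that $w=1$. By Lemma~\ref{L:trivial}, the regrouping \eqref{E:regroup} can be carried out away from $\Lambda$. So $\wh Z_w$ has a summand $C^+$ that contains $S$ and misses the belt spheres. Extend the homeomorphism $h$ of Proposition~\ref{P:local}\,a) by the identity. The result is a homeomorphism of $\wh Z_w\cong\bx_{p,q}$ that carries $L_w$ to a smooth link. By Theorem~\ref{T:wall} it is isotopic to a diffeomorphism, so $L_w$ is topologically isotopic to a smooth link.

For arbitrary $w$, the manifold $\wh Z_w^+=\wh N_w\cs C^+$ has such a summand. The same argument proves the last statement of the theorem. \qed

\section{The $10/8$ inequality for amenable covers}\label{S:amenable}

It remains to prove Theorem~\ref{T:D}. Let $X$, $B$ and $f$ be as in its statement, and write $w_2(X)=f^*\omega$. A large compact piece of the cover of $X$ has boundary, so Theorem~\ref{T:furuta} does not apply to it directly. We cut a piece out of the cover of a bordism instead. The boundary of that piece is a closed spin manifold, most of which lies in the covers of the two ends.

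\subsection*{The bordism}

\begin{lemma}\label{L:bordism}
For some $\ell\ge1$ there is a compact oriented smooth $5$-manifold $V$ with $\partial V=X'\sqcup-Y$, where $X'$ consists of $\ell$ copies of $X$ and $Y$ is a disjoint union of $K3$ surfaces with either orientation. Moreover $f$ extends to a map $f:V\to K(B,1)$ with $w_2(V)=f^*\omega$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the homotopy fiber of
\[
w_2+\omega:\ BSO\times K(B,1)\longrightarrow K(\Z/2,2).
\]
The map $\mathcal B\to BSO\times K(B,1)$ has fiber $K(\Z/2,1)$, so it is an isomorphism on rational homology. Let $\Omega_4(\mathcal B)$ be the bordism group of smooth manifolds with a lift of the stable normal bundle to $\mathcal B$. The Pontryagin--Thom construction, the rational Hurewicz theorem for spectra and the Thom isomorphism give
\[
\Omega_4(\mathcal B)\otimes\Q\ \cong\ H_4(\mathcal B;\Q)\ \cong\ H_4(BSO;\Q)\oplus H_4(B;\Q).
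\]
The two components of a bordism class are determined by its signature and by the image of its fundamental class.

The pair $(X,f)$ admits a $\mathcal B$-structure, and so does $K3$ with a constant map. The class $16[X]+\sigma(X)[K3]$ has both components zero, so it has finite order. A null-bordism of a positive multiple is the required $V$.
\end{proof}

Note that $\sigma(Y)=\ell\,\sigma(X)$. Let $\wt V$ be the regular $B$-cover of $V$ determined by $f$, with boundary $\wt X'\sqcup-\wt Y$. It is spin, because $\omega$ pulls back to zero in the universal cover of $K(B,1)$. The cover $\wt Y\to Y$ is trivial, because the components of $Y$ are simply-connected.

\subsection*{F\o lner pieces}
Triangulate $V$ smoothly, and lift the triangulation to $\wt V$. From now on, \emph{simplex} means a simplex of the second barycentric subdivision. Choose one lift $\tau$ of each simplex of $V$. Every simplex of $\wt V$ is then uniquely of the form $\gamma\tau$, with $\gamma\in B$ and $\tau$ a chosen lift.

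Let $D$ be a finite subcomplex of the unsubdivided triangulation of $\wt V$ that contains the chosen lifts. Write $\nu(\cdot)$ for the union of all closed simplices meeting a set. By local finiteness there is a finite set $U\subset B$, containing the identity, such that for each chosen lift $\tau$:
\begin{itemize}
\item[(i)] if $\gamma\tau\subset\nu(D)$, then $\gamma\in U$;
\item[(ii)] $UD$ contains $\nu(\tau)$ and every component of $\wt Y$ that meets $\tau$.
\end{itemize}

Since $B$ is amenable and finitely generated, it has nonempty finite subsets $F_i$ with $|F_i\gamma\,\triangle\,F_i|/|F_i|\to0$ for every $\gamma\in B$. Put $n_i=|F_i|$. Then
\begin{equation}\label{E:folner}
|F_iU|=n_i+o(n_i),\qquad \big|\{\gamma\in B:\gamma U\subset F_i\}\big|=n_i+o(n_i).
\end{equation}

Let $V_i=\nu(F_iD)$. This is a second derived neighborhood, so it is a compact PL $5$-manifold \cite[Chapter 3]{RS}, and $\partial V_i$ contains $V_i\cap\partial\wt V$. By (i), every simplex $\gamma\tau$ of $V_i$ has $\gamma\in F_iU$.

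Call a simplex $\gamma\tau$ \emph{inner} if $\gamma U\subset F_i$. By (ii), $V_i$ contains every simplex and every component of $\wt Y$ that meets an inner simplex. In particular, an inner simplex that lies in $\partial V_i$ must lie in $\partial\wt V$. By \eqref{E:folner}, only $o(n_i)$ simplices of $V_i$ fail to be inner.

Let $Y_i$ be the union of the components of $\wt Y$ that contain an inner simplex. These are components of $\partial V_i$. Let $Q_i$ be the union of the remaining components of $\partial V_i$, and put $X_i=V_i\cap\wt X'\subset Q_i$.

\begin{lemma}\label{L:folner}
The closed PL $4$-manifold $Q_i$ is spin, and
\begin{itemize}
\item[\bf a)] $\sigma(Q_i)=\ell\,\sigma(X)\,n_i+o(n_i)$;
\item[\bf b)] $b_2(Q_i)\le\ell\,b_2^{(2)}(X;f)\,n_i+o(n_i)$.
\end{itemize}
\end{lemma}

\begin{proof}
The manifold $V_i$ has codimension zero in the spin manifold $\wt V$, so it and its boundary are spin.

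Fix a component of $Y$, and the chosen lift $\tau$ of one of its simplices. Each lift of the component contains $\gamma\tau$ for exactly one $\gamma$. That lift belongs to $Y_i$ if $\gamma U\subset F_i$, and only if $\gamma\in F_iU$. By \eqref{E:folner}, $Y_i$ therefore contains $n_i+o(n_i)$ lifts of each component of $Y$. Since $\partial V_i=Q_i\sqcup-Y_i$ has signature zero, a) follows.

For b), observe that every inner simplex of $Q_i$ lies in $X_i$. So $Q_i$ is obtained from $X_i$ by adding $o(n_i)$ simplices, and
\[
b_2(Q_i)\le b_2(X_i)+o(n_i).
\]
The real $2$-chains of the finite complex $X_i$ that are closed and coclosed in $X_i$ form a space of dimension $b_2(X_i)$. Let $\mathcal H_i$ be the subspace of those supported on inner simplices. It is cut out by $o(n_i)$ linear conditions, so $\dim\mathcal H_i\ge b_2(X_i)-o(n_i)$.

A chain in $\mathcal H_i$ is closed in $\wt X'$. It is also coclosed there, since a $3$-simplex of $\wt X'$ that is not in $X_i$ has no inner face. Thus $\mathcal H_i$ lies in the image of the projection $\Pi$ of \eqref{E:trace}, taken for $\wt X'$. Let $\Pi_i$ be the orthogonal projection onto $\mathcal H_i$. Summing over the $2$-simplices $\eta$ of $X_i$, we get
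\[
\dim\mathcal H_i=\sum_\eta\langle\Pi_i\eta,\eta\rangle
\ \le\ \sum_\eta\langle\Pi\eta,\eta\rangle
\ \le\ |F_iU|\cdot\ell\,b_2^{(2)}(X;f).
\]
The last step holds because $X_i$ contains at most $|F_iU|$ lifts of each $2$-simplex of $X'$. Now b) follows from \eqref{E:folner}.
\end{proof}

\subsection*{Proof of Theorem \ref{T:D}}
Every PL $4$-manifold has a smooth structure, so Theorem~\ref{T:furuta} gives $b_2(Q_i)\ge\frac{10}{8}|\sigma(Q_i)|$. Substitute the estimates of Lemma~\ref{L:folner}, divide by $\ell n_i$, and let $i\to\infty$. \qed

\end{document}
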